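\documentclass[11pt,oneside]{amsart}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A Jones--Wolff theorem in space]{A Jones--Wolff theorem for the logarithmic kernel in three and four dimensions, with application to balayage}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a positive measure with compact support in $\R^n$, $n\leqslant4$, and let $R\mu(x)=\mathrm{p.v.}\int(x-y)|x-y|^{-2}\,d\mu(y)$ be its logarithmic field. We prove that the part of $\mu$ lying on any level set of $R\mu$ is carried by a set of $\sigma$-finite length. No growth or integrability condition is imposed. For planar equilibrium measures this is the theorem of Jones and Wolff, in the sharp form due to Wolff. We also show that the logarithmic balayage of a point mass, whenever it exists, is carried by a set of $\sigma$-finite length, that a measure in equilibrium with a Lipschitz external force has no part of dimension strictly between $1$ and $2$, and that sufficiently regular probability measures satisfy the sharp inequality $\int\log(|x|\,|R\mu(x)|)\,d\mu(x)\geqslant-1$. The analogue of the main theorem fails for every Riesz kernel of order $1<\alpha<n$. The proofs rest on an identity in $\R^4$ which links $\log|R\mu|$ with the Gauss--Kronecker curvature of the equipotential surfaces.
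\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

Sweeping (balayage) relative to the Riesz kernel $\kappa_\alpha(x,y)=|x-y|^{\alpha-n}$ on $\R^n$, $0<\alpha\leqslant2$, goes back to M.~Riesz; see Landkof \cite{L}. In their study of the associated Green kernels, Fuglede and Zorii \cite[Section~3]{FZ} use the Kelvin transform to identify a swept point mass with an equilibrium measure, and deduce that a measure swept onto a closed set from outside does not charge sets of zero capacity. This bounds the dimension of swept measures from below by $n-\alpha$.

Upper bounds lie much deeper. The model result concerns the kernel $\kappa(x,y)=-\log|x-y|$, the limiting case $\alpha=n$, in the plane. Following the work of Makarov \cite{Ma} and Carleson \cite{Ca}, Jones and Wolff \cite{JW} proved that every planar equilibrium measure, and hence every planar harmonic measure, has dimension at most $1$, and Wolff \cite{W1} showed that it is carried by a set of $\sigma$-finite length. The content of this theorem is that the field of the measure cannot vanish on a set of positive mass where the linear density is zero. The proofs use the maximum principle and the holomorphy of the field. For the Newtonian kernel in $\R^n$, $n\geqslant3$, the corresponding statement is false \cite{W2,LVV}.

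Our aim is to show that the theorem does survive in three and four dimensions if one keeps the logarithmic kernel, although both the maximum principle and holomorphy are then lost. Write
\[R\mu(x)=\lim_{r\to0}\int_{|x-y|>r}\frac{x-y}{|x-y|^2}\,d\mu(y).\]
The main result, Theorem~\ref{th-main}, says that for {\it every\/} positive measure $\mu$ with compact support in $\R^n$, $n\leqslant4$, and every $c\in\R^n$,
\[\limsup_{r\to0}\frac{\mu(B(x,r))}{r}>0\quad\text{for $\mu$-almost all $x$ such that \ }R\mu(x)=c.\]
The restriction of $\mu$ to $\{R\mu=c\}$ is therefore carried by a set of $\sigma$-finite length. The logarithmic kernel is exceptional in this respect: the analogous assertion fails for each Riesz kernel of order $1<\alpha<n$ (Theorem~\ref{th-riesz}). We have not been able to decide the logarithmic case for $n\geqslant5$.

Whether a measure can annihilate its own field almost everywhere was asked, in the plane, by Tolsa and Verdera \cite{TV}. They, and Melnikov, Poltoratski and Volberg \cite{MPV}, obtained uniqueness theorems under additional hypotheses, such as absolute continuity with respect to area or summability of the maximal Cauchy transform. For $n\geqslant3$ the operator $R$ is a Riesz transform of codimension greater than one, a range in which the lack of a maximum principle is a well-known obstacle \cite{EN}. Menger curvature \cite{Me}, reflectionless measures in the weak sense \cite{JN}, and the recent solution of the David--Semmes problem in higher codimension \cite{OA} all belong to an $L^2$ theory; see \cite{To} for a survey. A condition holding merely almost everywhere gives no access to that theory, because the force may concentrate on a null set. This happens already for the arcsine distribution, whose field vanishes on the open segment.

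Our main tool is a pointwise identity in $\R^4$ (Theorem~\ref{th-id}). For a smooth measure, it expresses $\log|R\mu|\,d\mu$ as the sum of a divergence, a curvature term which the Gauss--Bonnet theorem can handle, and the determinant of a positive definite matrix. The idea of estimating the integral of the logarithm of the field by means of a topological term of known sign is that of \cite{Ca,JW}. The Gauss--Bonnet theorem has been applied to level sets in a similar spirit by Stern \cite{St}, and the Morse-theoretic argument of Section~\ref{sec-euler} is familiar from the theory of $p$-convexity \cite{Sha,HL}. The identity itself appears to be new.

In Section~\ref{sec2} we fix the notation and describe the Hessian of a logarithmic potential. Section~\ref{sec3} deals with the topology and the total curvature of the equipotential surfaces. In Section~\ref{sec4} we prove the identity and derive from it the sharp inequality
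\[\int\log\bigl(|x-z|\,|R\mu(x)|\bigr)\,d\mu(x)\geqslant-1,\quad z\in\R^n,\]
for sufficiently regular probability measures (Corollary~\ref{cor-sharp}), together with a local version (Theorem~\ref{th-local}).

Section~\ref{sec5} contains the main theorem and its applications. An equilibrium measure obeying Frostman's maximum principle is carried by a set of $\sigma$-finite length, and so is the logarithmic balayage of a point mass whenever it exists (Corollaries~\ref{cor-max} and~\ref{cor-bal}). For $n=2$ this gives another proof of Wolff's theorem. If the field is only H\"older continuous of order $\tau$ on a set, instead of being constant, then the dimension of the measure on that set avoids the interval $(1,1+\tau)$ (Theorem~\ref{th-gap}). This applies to equilibrium in an external field.

\section{Basic notions of logarithmic potential theory in space}\label{sec2}

\subsection{Measures, potentials, fields}

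Unless otherwise stated, a {\it measure\/} is a positive Radon measure with compact support. Its total mass is $\|\mu\|$. We denote by $B(x,r)$ the closed ball, and put $B_r:=B(0,r)$. A set has {\it $\sigma$-finite length\/} if it is a countable union of sets of finite one-dimensional Hausdorff measure. We write
\[u_\mu(x):=-\kappa\mu(x)=\int\log|x-y|\,d\mu(y),\quad K(x):=\frac{x}{|x|^2},\quad R_r\mu(x):=\int_{|x-y|>r}K(x-y)\,d\mu(y).\]
The {\it field\/} $R\mu(x)$ is the limit of $R_r\mu(x)$ as $r\to0$, whenever it exists. These quantities do not change when $\R^n$, $n\leqslant4$, is regarded as a subspace of $\R^4$. We shall therefore carry out the proofs in $\R^4$. Note that $K$ is locally square integrable in $\R^4$, so that, by Minkowski's inequality,
\begin{equation}\label{L2}\|R\mu\|_{L^2(B_3)}\leqslant C\|\mu\|.\end{equation}
Here and below $L^2$ refers to Lebesgue measure, and $C$ is a constant which may change from line to line.

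Fix a radial function $\varphi\in C_0^\infty(\R^4)$, $\varphi\geqslant0$, of integral $1$, supported by $B_1$ and strictly positive on $B_{1/2}$. Put $\varphi_\rho(x):=\rho^{-4}\varphi(x/\rho)$ and $K_\rho:=K*\varphi_\rho$. Then
\begin{equation}\label{Krho}
|K_\rho(x)|\leqslant\frac{C}{\rho+|x|}\quad\text{for all }x,\qquad|K_\rho(x)-K(x)|\leqslant\frac{C\rho^2}{|x|^3}\quad\text{for }|x|\geqslant2\rho,
\end{equation}
the latter by Taylor's formula, $\varphi$ being even.

\subsection{The Hessian of a logarithmic potential}\label{sec-hess}

We call a measure {\it smooth\/} if $d\mu=f\,dx$ with $f\in C_0^\infty(\R^4)$, $f\geqslant0$, $f\not\equiv0$. For such $\mu$ and for $c\in\R^4$ we use throughout the notation
\[u(x):=u_\mu(x)-c\cdot x,\quad V:=\nabla u=R\mu-c,\quad H:=\nabla^2u,\quad\lambda(x):=\int\frac{d\mu(y)}{|x-y|^2}.\]
All these functions are of class $C^\infty$, and
\begin{equation}\label{lap}\Delta u=2\lambda,\qquad-\Delta\lambda=4\pi^2f.\end{equation}
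Where $V\ne0$, we put $\nu:=V/|V|$ and denote by $T$ the restriction of the quadratic form $H$ to the three-dimensional space $\nu^\perp$. Then $W:=T/|V|$ is the Weingarten map of the level surface of $u$, that is, the differential of its Gauss map $\nu$.

\begin{lemma}\label{l-hess}
{\rm(a)} The matrix $\lambda I-H$ is positive definite, the eigenvalues of $H$ lie in $(-\lambda,\lambda)$, and $H$ has strictly positive trace on every two-dimensional subspace.

{\rm(b)} The function $|V|^{-2}$ is locally integrable. If a vector field $Y$ is smooth on $\{V\ne0\}$ and locally satisfies $|Y|\leqslant C|V|^{-1}$ and $|\dv Y|\leqslant C|V|^{-2}$, then its pointwise divergence is also its divergence in the sense of distributions on $\R^4$.
\end{lemma}

\begin{proof}
Differentiation gives $H=\lambda I-P$, where
\begin{equation}\label{P}P(x):=2\int K(x-y)\otimes K(x-y)\,d\mu(y).\end{equation}
The matrix $P$ is positive definite, as $\mu$ is not carried by a hyperplane, and $\tr P=2\lambda$. Hence its eigenvalues lie in $(0,2\lambda)$. The trace of $H$ on a two-dimensional subspace equals the trace of $P$ on the orthogonal complement. This proves (a).

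It follows that $H$ has at least three positive eigenvalues. Near any point, three of the components of $V$ can therefore be included in a system of coordinates. Thus $\{|V|\leqslant\delta\}$ meets each compact set in a set of volume $O(\delta^3)$, and $|V|^{-2}$ is locally integrable. Let $\eta$ be a smooth function equal to $0$ on $[0,1]$ and to $1$ on $[2,+\infty)$. The integral of $|Y|\,|\nabla\eta(|V|/\delta)|$ over a compact set is $O(\delta)$, and we obtain (b) by letting $\delta\to0$ in $\dv\bigl(\eta(|V|/\delta)Y\bigr)$.
\end{proof}

The next estimate is uniform with respect to $\mu$ and $c$. Put
\[m(\mu):=\int\frac{d\mu(y)}{(1+|y|)^2}.\]

\begin{lemma}\label{l-apriori}
There is an absolute constant $C$ such that
\[\int_{B_2}\frac{\lambda+\lambda^2}{|V|}\,dx\leqslant C\bigl(1+m(\mu)\bigr).\]
\end{lemma}

\begin{proof}
By (\ref{lap}) and Lemma~\ref{l-hess}(a), $\dv\nu=(2\lambda-H\nu\cdot\nu)/|V|\geqslant\lambda/|V|$. Fix a smooth function $\zeta\geqslant0$ supported by $B_3$ and equal to $1$ on $B_2$. By Lemma~\ref{l-hess}(b), the integral in question does not exceed
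\[\int\zeta(1+\lambda)\dv\nu\,dx=-\int\nu\cdot\nabla\bigl(\zeta(1+\lambda)\bigr)\,dx\leqslant C\int_{B_3}\bigl(1+\lambda+|\nabla\lambda|\bigr)\,dx.\]
It remains to note that $\int_{B_3}\bigl(|x-y|^{-2}+|x-y|^{-3}\bigr)\,dx\leqslant C(1+|y|)^{-2}$.
\end{proof}

\section{Equipotential surfaces}\label{sec3}

We keep the notation of Section~\ref{sec-hess}, and write $\Omega_t:=\{u\leqslant t\}$ and $\Sigma_t:=\{u=t\}$. By Sard's theorem almost every $t$ is a regular value of $u$; then $\Sigma_t$ is a smooth hypersurface, with surface measure $\sigma$.

\subsection{The Euler characteristic}\label{sec-euler}

We need the basic theorem of Morse theory on manifolds with boundary \cite{Br,GM}. Let $D\subset\R^4$ be a closed region with smooth boundary, and let $g$ be a smooth function on $D$ with compact sublevel sets. Assume that $\nabla g\ne0$ on $\partial D$, and that the critical points of $g$ and of $g|_{\partial D}$ are nondegenerate. As $t$ increases, the homotopy type of $\{g\leqslant t\}$ changes by the attachment of one cell for each critical point of $g$, and one cell for each critical point of $g|_{\partial D}$ at which $\nabla g$ points into $D$. The dimension of the cell is the index of the point.

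\begin{lemma}\label{l-euler}
Let $B$ be a closed ball, and let $t$ be a regular value of both $u$ and $u|_{\partial B}$. Then the Euler characteristic $\chi(\Omega_t\cap B)$ equals the number of components of $\Omega_t\cap B$. In particular, it is\/ ${}\geqslant0$.
\end{lemma}

\begin{proof}
For almost every $e\in\R^4$ the function $u(x)+e\cdot x$ satisfies the above assumptions on $D=B$. If $e$ is small, then by transversality this perturbation does not change the topological type of $\Omega_t\cap B$, nor does it change $H$. We may thus suppose that $u$ itself satisfies those assumptions.

By Lemma~\ref{l-hess}(a), each critical point of $u$ has index $0$ or $1$. Let $\rho$ be the radius of $B$. At a critical point of $u|_{\partial B}$ where $\nabla u$ points into $B$, the Hessian of $u|_{\partial B}$ is the restriction of $H+\rho^{-1}|V|I$ to the tangent space, so that the index is again $0$ or $1$. Hence $B$ is obtained from $\Omega_t\cap B$ by attaching cells of dimension at most $1$, and the relative homology of this pair vanishes in degrees ${}\geqslant2$. Since $B$ is contractible, the exact sequence of the pair shows that the homology of $\Omega_t\cap B$ vanishes in degrees ${}\geqslant1$.
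\end{proof}

\subsection{A local Gauss--Bonnet inequality}

\begin{definition}
A function $\psi$ is an {\it admissible cutoff\/} if $\psi=w*1_{B_\rho}$, where $\rho>0$, $w\in C_0^\infty(\R^4)$, $w\geqslant0$, and $\supp w+B_\rho$ lies in the interior of $B_1$.
\end{definition}

If $E\subset O\subset B_1$ with $E$ compact and $O$ open, there is clearly an admissible cutoff $\psi\leqslant1$ which equals $1$ near $E$ and has support in $O$.

\begin{lemma}\label{l-GB}
For every admissible cutoff $\psi$ there is a constant $C$, independent of $\mu$ and $c$, such that
\[\int\psi\,\frac{\det T}{|V|^2}\,dx\geqslant-C\int_{B_2}\Bigl(|V|+\frac{\lambda^2}{|V|}\Bigr)\,dx.\]
\end{lemma}

\begin{proof}
We begin as in the proof of the kinematic formula of integral geometry. Let $t$ be a regular value of $u$. The map $\Phi(x,r):=x+r\nu(x)$ from $\Sigma_t\times\R$ to $\R^4$ has Jacobian $\det(I+rW(x))$. Almost every $z\in\R^4$ is a regular value of $\Phi$ lying outside $\Phi(\Sigma_t\times\{0,\rho,-\rho\})$. For such $z$ the sphere $\partial B(z,\rho)$ is transversal to $\Sigma_t$, and Morse theory applies to $g(x):=|x-z|^2/2$ on $\Omega_t$. The only possible critical point of $g$ is the minimum point $z$. The critical points of $g|_{\Sigma_t}$ at which $\nabla g$ points into $\Omega_t$ are those $x$ for which $z=\Phi(x,r)$ with $r>0$, and there the Hessian of $g|_{\Sigma_t}$ is $I+rW(x)$. Consequently, by Lemma~\ref{l-euler},
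\[0\leqslant\chi\bigl(\Omega_t\cap B(z,\rho)\bigr)=1_{\Omega_t}(z)+\sum_{\Phi(x,r)=z,\ 0<r<\rho}\operatorname{sign}\det\bigl(I+rW(x)\bigr).\]
Multiplying by $w(z)$ and integrating, we get from the area formula
\[0\leqslant\int_{\Omega_t}w\,dx+\int_{\Sigma_t}\int_0^\rho w(x+r\nu)\det(I+rW)\,dr\,d\sigma.\]
For $e$ in the unit sphere $S^3$, put $a(x,e):=\int_0^\rho w(x+re)\,r^3\,dr$. Since $\det(I+rW)-r^3\det W$ is bounded by $C(1+|W|^2)$, it follows that
\begin{equation}\label{kin}
\int_{\Sigma_t}a(x,\nu)\det W\,d\sigma\geqslant-\int_{\Omega_t}w\,dx-C\int_{\Sigma_t\cap B_1}\bigl(1+|W|^2\bigr)\,d\sigma.
\end{equation}

We next remove the dependence on $\nu$. The mean value of $a(x,\cdot)$ over $S^3$ is $\psi(x)/(2\pi^2)$. Solving Poisson's equation on $S^3$ with $x$ as a parameter and taking the spherical gradient of the solution, we obtain a smooth field $X(x,e)\perp e$, vanishing for $x$ outside $\supp w+B_\rho$, such that
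\[\dv_eX(x,e)=a(x,e)-\psi(x)/(2\pi^2).\]
The field $X(x,\nu(x))$ is tangent to $\Sigma_t$. The cofactor tensor $W^c$ of $W$ is symmetric, satisfies $WW^c=(\det W)I$, and is divergence free on $\Sigma_t$ by the Codazzi equations \cite{Re}. By the chain rule, therefore,
\[\dv_{\Sigma_t}\bigl(W^cX(x,\nu(x))\bigr)=(\dv_eX)\det W+\tr(W^cD_xX),\]
where $D_xX$ stands for the tangential part of the derivative in the first variable. The left-hand side has integral zero, and $|W^c|\leqslant C|W|^2$. Hence (\ref{kin}) remains valid with $\psi/(2\pi^2)$ in place of $a(x,\nu)$.

Now integrate the resulting inequality over $t<t^*:=\max_{B_1}u$; for larger $t$ the surface $\Sigma_t$ does not meet $B_1$. The coarea formula, which is applicable by Lemma~\ref{l-hess}(b), and the bound $|W|\leqslant C\lambda/|V|$ give
\[\frac1{2\pi^2}\int\psi\,\frac{\det T}{|V|^2}\,dx\geqslant-\int(t^*-u)\,w\,dx-C\int_{B_1}\Bigl(|V|+\frac{\lambda^2}{|V|}\Bigr)\,dx.\]
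As $u$ is subharmonic, $t^*$ does not exceed the mean of $u$ over some unit ball contained in $B_2$. If $\bar u$ is the mean of $u$ over $B_2$, then by Poincar\'e's inequality
\[\int(t^*-u)\,w\,dx\leqslant C\int_{B_2}|u-\bar u|\,dx\leqslant C\int_{B_2}|V|\,dx,\]
and the lemma follows.
\end{proof}

\section{The logarithm of the field}\label{sec4}

\subsection{The basic identity}

\begin{theorem}\label{th-id}
In the notation of Section\/~{\rm\ref{sec-hess}}, let $\ell:=\log|V|$ and
\[Z:=\ell\,\nabla\lambda-\lambda\nabla\ell+\lambda^2\frac{V}{|V|^2}.\]
Then, pointwise on $\{V\ne0\}$ and in the sense of distributions on $\R^4$,
\begin{equation}\label{id}
2\pi^2f\log|V|=\frac{\det T}{|V|^2}+\frac{\det(\lambda I-T)}{|V|^2}-\frac12\dv Z.
\end{equation}
Moreover, $\det(\lambda I-T)>0$.
\end{theorem}

\begin{proof}
Put $h:=H\nu\cdot\nu$, and let $|\cdot|$ denote the Hilbert--Schmidt norm of a matrix. From $\nabla\ell=HV/|V|^2$ and (\ref{lap}) we get
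\[\Delta\ell=\frac{|H|^2-2|H\nu|^2+2V\cdot\nabla\lambda}{|V|^2},\qquad
\dv\Bigl(\lambda^2\frac{V}{|V|^2}\Bigr)=\frac{2\lambda V\cdot\nabla\lambda+2\lambda^2(\lambda-h)}{|V|^2}.\]
The terms containing $\nabla\lambda$ thus cancel in $\dv Z$, and
\begin{equation}\label{divZ}
\dv Z=-4\pi^2f\ell+\frac{\lambda}{|V|^2}\bigl(2\lambda^2-2\lambda h-|H|^2+2|H\nu|^2\bigr).
\end{equation}
Let $e_1$ and $e_2$ be the first two elementary symmetric functions of the eigenvalues of $T$. Decomposing $H$ according to $\R^4=\R\nu\oplus\nu^\perp$, we find
\[|H|^2-2|H\nu|^2=|T|^2-h^2=e_1^2-2e_2-h^2,\qquad h=2\lambda-e_1.\]
Hence the bracket in (\ref{divZ}) equals
\[2\lambda^2-2\lambda(2\lambda-e_1)-e_1^2+2e_2+(2\lambda-e_1)^2=2(\lambda^2-\lambda e_1+e_2).\]
Since $T$ acts in a space of dimension three,
\[\lambda(\lambda^2-\lambda e_1+e_2)=\det(\lambda I-T)+\det T,\]
which yields (\ref{id}) pointwise. The remaining assertions follow from Lemma~\ref{l-hess}.
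\end{proof}

\begin{remark}
By (\ref{P}) and the Cauchy--Binet formula,
\[\det(\lambda I-T)=\frac43\iiint\det\bigl(K(x-y_1),K(x-y_2),K(x-y_3),\nu(x)\bigr)^2\,d\mu(y_1)\,d\mu(y_2)\,d\mu(y_3).\]
For $c=0$ and a measure carried by a two-dimensional plane this expression vanishes. It thus measures how far $\mu$ is from being planar. The point of Theorem~\ref{th-id} is that it enters with the favourable sign.
\end{remark}

\subsection{A sharp global inequality}

\begin{theorem}\label{th-global}
Let $\mu$ be a smooth probability measure, let $c=0$, and let $N(t)$ be the number of components of $\{u_\mu\leqslant t\}$. Then
\[\int\log|R\mu|\,d\mu+\min u_\mu+1=\int_{\min u_\mu}^{+\infty}\bigl(N(t)-1\bigr)\,dt+\frac1{2\pi^2}\int\frac{\det(\lambda I-T)}{|V|^2}\,dx\geqslant0.\]
\end{theorem}

\begin{proof}
The sets $\Omega_t$ are now compact. For a regular value $t$, the Gauss map of $\Sigma_t$ has degree $\chi(\Omega_t)$ by Hopf's form of the Gauss--Bonnet theorem \cite[\S\,6]{Mi}. Applying Lemma~\ref{l-euler} to a large ball, we get $\int_{\Sigma_t}\det W\,d\sigma=2\pi^2N(t)$. By the coarea formula,
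\[\int_{\Omega_t}\frac{\det T}{|V|^2}\,dx=2\pi^2\int_{\min u}^tN(\tau)\,d\tau.\]
As $|x|\to+\infty$ we have $u=\log|x|+O(|x|^{-1})$, and this expansion may be differentiated. Therefore
\[Z=(2\log|x|+2)\frac{x}{|x|^4}+O\Bigl(\frac{\log|x|}{|x|^4}\Bigr).\]
For large $t$ the surface $\Sigma_t$ is star-shaped, has area $O(e^{3t})$, and satisfies $\log|x|=t+O(e^{-t})$. The flux of $Z$ through it is thus $4\pi^2(t+1)+o(1)$. It remains to integrate (\ref{id}) over $\Omega_t$, divide by $2\pi^2$, and let $t\to+\infty$.
\end{proof}

\begin{corollary}\label{cor-sharp}
Let $\mu$ be a probability measure on $\R^n$, $2\leqslant n\leqslant4$, such that $\int_{B(x,r)}|x-y|^{-1}\,d\mu(y)\to0$ as $r\to0$, uniformly in $x$. Then
\[\int\log\bigl(|x-z|\,|R\mu(x)|\bigr)\,d\mu(x)\geqslant-1\quad\text{for every \ }z\in\R^n.\]
Equality holds for the uniform distribution on a two-dimensional disc centered at $z$.
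\end{corollary}

\begin{proof}
By the assumption, $u_\mu$ and $R\mu$ are continuous on $\R^4$. Put $\mu_\varepsilon:=\mu*\varphi_\varepsilon$. For $\delta>0$, Theorem~\ref{th-global} gives $\int\log(\delta+|R\mu_\varepsilon|)\,d\mu_\varepsilon+u_{\mu_\varepsilon}(z)\geqslant-1$. Let first $\varepsilon\to0$ and then $\delta\to0$. For the unit disc centered at $0$ we have $R\mu(x)=x$ on the disc and $\int\log|x|\,d\mu=-1/2$.
\end{proof}

\subsection{A local inequality}

\begin{theorem}\label{th-local}
For every admissible cutoff $\psi$ there is a constant $C$ such that, for all smooth measures $\mu$ and all $c\in\R^4$,
\[\int\psi\log|R\mu-c|\,d\mu\geqslant-C\Bigl(1+m(\mu)+\|R\mu-c\|^2_{L^2(B_2)}\Bigr).\]
\end{theorem}

\begin{proof}
Test (\ref{id}) with $\psi$ and drop the positive term. This gives
\[2\pi^2\int\psi\,\ell\,d\mu\geqslant\int\psi\,\frac{\det T}{|V|^2}\,dx+\frac12\int\nabla\psi\cdot Z\,dx.\]
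A further integration by parts, justified by Lemma~\ref{l-hess}(b), shows that
\[\int\nabla\psi\cdot Z\,dx=\int\Bigl(-\lambda\ell\,\Delta\psi-2\lambda\nabla\psi\cdot\nabla\ell+\lambda^2\frac{\nabla\psi\cdot V}{|V|^2}\Bigr)\,dx.\]
Here $|\nabla\ell|\leqslant\lambda/|V|$, and
\[\lambda|\ell|\leqslant\frac{\lambda}{|V|}+\lambda|V|^{1/2}\leqslant\frac{\lambda+\lambda^2}{|V|}+|V|^2.\]
The theorem now follows from Lemmas~\ref{l-apriori} and~\ref{l-GB}.
\end{proof}

\section{The Jones--Wolff theorem in space}\label{sec5}

\subsection{Level sets of the field}

\begin{theorem}\label{th-main}
Let $\mu$ be a positive measure with compact support in $\R^n$, $n\leqslant4$, and let $c\in\R^n$. Then
\[\limsup_{r\to0}\frac{\mu(B(x,r))}{r}>0\]
at $\mu$-almost every point $x$ where $R\mu(x)$ exists and equals $c$. Consequently, the restriction of $\mu$ to $\{R\mu=c\}$ is carried by a set of $\sigma$-finite length.
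\end{theorem}

\begin{proof}
The set where the upper limit exceeds $1/j$ has finite length for every $j\in\mathbb N$ \cite[Theorem~6.9]{Mat}, so the latter assertion follows from the former. We may assume that $n=4$ and, after a dilation, that $\supp\mu\subset B_{1/2}$.

Suppose that the former assertion fails. By Egorov's theorem there is a compact set $E\subset\supp\mu$ with $\mu(E)>0$ such that, as $r\to0$,
\begin{equation}\label{unif}
\frac{\mu(B(x,r))}{r}\to0\quad\text{and}\quad R_r\mu(x)\to c\quad\text{uniformly for \ }x\in E.
\end{equation}
Both quantities are then bounded for $x\in E$, $r>0$. We shall regularize $\mu$ in such a way as to contradict Theorem~\ref{th-local}. The constants below may depend on $\mu$, $E$ and $c$, but not on the parameters $\theta$ and $\varepsilon$ of the regularization.

Put $d(y):=\dist(y,E)$. Comparing $y$ with a nearest point of $E$, we see that
\begin{equation}\label{growth}
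\mu(B(y,r))\leqslant Cr\quad\text{for }r\geqslant d(y)/2,\qquad|R_r\mu(y)|\leqslant C\quad\text{for }r\geqslant8d(y),\ r>0.
\end{equation}
Consider the Marcinkiewicz integral
\[M(y):=\int_{|y-z|>8d(y)}\frac{d(z)^2}{|y-z|^3}\,d\mu(z).\]
In its domain of integration $|y-z|\geqslant d(z)/2$. By Fubini's theorem and (\ref{growth}),
\begin{equation}\label{marc}
\int M\,d\mu\leqslant\int_{\R^4\setminus E}d(z)^2\int_{|y-z|\geqslant d(z)/2}\frac{d\mu(y)}{|y-z|^3}\,d\mu(z)\leqslant C.
\end{equation}

For $\theta,\varepsilon\in(0,1/8)$ define $\rho(y):=\varepsilon+\theta d(y)$, and let $\tilde\mu$ be the smooth measure with density $x\mapsto\int\varphi_{\rho(y)}(x-y)\,d\mu(y)$. Then $\|\tilde\mu\|=\|\mu\|$ and
\[R\tilde\mu(x)=\int K_{\rho(z)}(x-z)\,d\mu(z).\]
Fix $y\in\supp\mu$ and $x\in B(y,\rho(y))$, and put $r:=8(\varepsilon+d(y))$, so that $\theta r/8\leqslant\rho(y)\leqslant r/8$. As $\rho$ has Lipschitz constant $\theta$, we have $\rho(y)\leqslant2(\rho(z)+|x-z|)$ for every $z$. Thus $|K_{\rho(z)}(x-z)|\leqslant C/\rho(y)$ by (\ref{Krho}). If $|y-z|>r$, then $|x-y|\leqslant|y-z|/8$ and $\rho(z)\leqslant|y-z|/4$, and the second estimate in (\ref{Krho}) yields
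\[|K_{\rho(z)}(x-z)-K(y-z)|\leqslant\frac{C\rho(y)}{|y-z|^2}+\frac{C\rho(z)^2}{|y-z|^3}\leqslant\frac{C\rho(y)}{|y-z|^2}+\frac{C\theta^2d(z)^2}{|y-z|^3}.\]
Altogether,
\begin{equation}\label{compare}
|R\tilde\mu(x)-R_r\mu(y)|\leqslant C\Bigl(\frac{\mu(B(y,r))}{\rho(y)}+\rho(y)\int_{|y-z|>r}\frac{d\mu(z)}{|y-z|^2}+\theta^2M(y)\Bigr).
\end{equation}
In view of (\ref{growth}), this implies
\begin{equation}\label{bad}
|R\tilde\mu(x)-c|\leqslant C\theta^{-1}\bigl(1+M(y)\bigr).
\end{equation}
If $y\in E$, then $\rho(y)=\varepsilon$ and $r=8\varepsilon$. By (\ref{unif}), the first two terms in the bracket in (\ref{compare}) then tend to $0$ with $\varepsilon$, uniformly in $y$, and so does $R_r\mu(y)-c$. Given $\theta$, we can therefore choose $\varepsilon<\theta$ so small that
\begin{equation}\label{good}
|R\tilde\mu(x)-c|\leqslant C\theta^2\bigl(1+M(y)\bigr)\quad\text{whenever \ }y\in E.
\end{equation}

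Choose an open set $O$ with $E\subset O\subset B_1$ and $\mu(O\setminus E)\leqslant\mu(E)$, and an admissible cutoff $\psi\leqslant1$ with support in $O$ which equals $1$ near $E$. For small $\theta$ the ball $B(y,\rho(y))$, $y\in\supp\mu$, misses $\supp\psi$ if $y\notin O$, while $\psi=1$ on this ball if $y\in E$. Taking $C\geqslant1$ in (\ref{bad}) and (\ref{good}), and using (\ref{marc}), we obtain
\begin{align*}
\int\psi\log|R\tilde\mu-c|\,d\tilde\mu&=\iint\psi(x)\log|R\tilde\mu(x)-c|\,\varphi_{\rho(y)}(x-y)\,dx\,d\mu(y)\\
&\leqslant\bigl(2\mu(E)-\mu(O\setminus E)\bigr)\log\theta+\int\log\bigl(C(1+M)\bigr)\,d\mu\\
&\leqslant\mu(E)\log\theta+C.
\end{align*}
This tends to $-\infty$ as $\theta\to0$. On the other hand, $m(\tilde\mu)\leqslant\|\mu\|$, so Theorem~\ref{th-local} and (\ref{L2}) bound the same integral from below independently of $\theta$ and $\varepsilon$. This contradiction completes the proof.
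\end{proof}

The next assertion settles, for positive measures, the spatial form of the question in \cite{TV} with an absolutely convergent field.

\begin{corollary}\label{cor-TV}
Let $\mu$ be a measure on $\R^n$, $n\leqslant4$. Then $R\mu(x)\ne0$ at $\mu$-almost every point $x$ where $\int|x-y|^{-1}\,d\mu(y)<+\infty$.
\end{corollary}

\begin{proof}
At such a point $\mu(B(x,r))/r\leqslant\int_{B(x,r)}|x-y|^{-1}\,d\mu(y)\to0$.
\end{proof}

\subsection{Equilibrium measures and swept measures}

\begin{corollary}\label{cor-max}
Let $\mu$ be a measure on $\R^n$, $n\leqslant4$. The restriction of $\mu$ to the set of points of local maximum of $\kappa\mu$ is carried by a set of $\sigma$-finite length. In particular, a logarithmic equilibrium measure whose potential nowhere exceeds the Robin constant is carried by such a set.
\end{corollary}

\begin{proof}
Let $u=u_\mu$ have a local minimum at $x$, and let $\mu(B(x,r))=o(r)$. By Theorem~\ref{th-main} it is enough to show that $R\mu(x)=0$. Since $u$ increases in the directions orthogonal to $\R^n$, the point $x$ is a point of local minimum also in $\R^4$. The convolution of $\log|\cdot|$ with $\varphi_r$ differs from $\log|z|$ at $z$ by at most $C\log(1+r^2/|z|^2)$. Hence
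\[u*\varphi_r(x)-u(x)\leqslant C\int\log\Bigl(1+\frac{r^2}{|x-y|^2}\Bigr)\,d\mu(y)=2Cr\int_0^{+\infty}\frac{\mu(B(x,r\tau))}{r\tau}\,\frac{d\tau}{1+\tau^2}=o(r).\]
As $u-u(x)\geqslant0$ near $x$ and $|\nabla\varphi_r|\leqslant Cr^{-1}\varphi_{2r}$, we get for small $r$
\[|K_r*\mu(x)|=|(u-u(x))*\nabla\varphi_r(x)|\leqslant Cr^{-1}\bigl(u*\varphi_{2r}(x)-u(x)\bigr)=o(1).\]
Finally, $K_r*\mu(x)-R_{2r}\mu(x)\to0$ by (\ref{Krho}). The last assertion follows because the potential of an equilibrium measure equals the Robin constant almost everywhere with respect to that measure.
\end{proof}

\begin{definition}
Let $A\subset\R^n$ be closed, $y\notin A$, and let $\varepsilon_y$ be the unit mass at $y$. A probability measure $\omega$ on $A$ (not necessarily of compact support) with $\int\log(2+|z|)\,d\omega(z)<+\infty$ is a {\it logarithmic balayage\/} of $\varepsilon_y$ if, for some constant $k$,
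\[\kappa\omega\leqslant\kappa\varepsilon_y+k\quad\text{everywhere on }\R^n,\qquad\kappa\omega=\kappa\varepsilon_y+k\quad\omega\text{-almost everywhere}.\]
\end{definition}

\begin{corollary}\label{cor-bal}
For $n\leqslant4$, every logarithmic balayage of a point mass is carried by a set of $\sigma$-finite length.
\end{corollary}

\begin{proof}
As in \cite{FZ}, we use the inversion $x\mapsto x^*$ in the unit sphere centered at $y$. The image $\omega^*$ of $\omega$ has compact support. Since $|x^*-z^*|=|x-z|/(|x-y|\,|z-y|)$,
\[\kappa\omega^*(x^*)=\kappa\omega(x)-\kappa\varepsilon_y(x)-\kappa\omega(y),\quad x\ne y.\]
Thus $\kappa\omega^*$ attains its maximum over $\R^n\setminus\{y\}$ at $\omega^*$-almost every point, and Corollary~\ref{cor-max} applies. The inversion is locally bi-Lipschitz on $\R^n\setminus\{y\}$, and so preserves sets of $\sigma$-finite length.
\end{proof}

\begin{remark}
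For $n=2$ and $A$ compact and nonpolar, harmonic measure is a logarithmic balayage, so that Corollary~\ref{cor-bal} contains the theorems of \cite{JW,W1}. For $n=3,4$ the maximum principle does not hold for all sets, and some hypothesis of this kind is necessary in the last two corollaries: the equilibrium measure of a ball is the uniform distribution on its boundary sphere. Its field does not vanish on the sphere, in agreement with Theorem~\ref{th-main}.
\end{remark}

\subsection{External fields. A gap in the dimension}

The {\it lower local dimension\/} of $\mu$ at $x$ is
\[\underline{\dim}\,(\mu,x):=\liminf_{r\to0}\frac{\log\mu(B(x,r))}{\log r}.\]
Where it exceeds $1$, the integral defining $R\mu(x)$ converges absolutely.

\begin{theorem}\label{th-gap}
Let $\mu$ be a measure on $\R^n$, $n\leqslant4$, and let $G$ be a Borel set on which $R\mu$ exists and satisfies a H\"older condition of order $\tau\in(0,1]$. Then
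\[\underline{\dim}\,(\mu,x)\notin(1,1+\tau)\quad\text{for $\mu$-almost all \ }x\in G.\]
\end{theorem}

\begin{proof}
We again take $n=4$. If the assertion fails, there are numbers $1<a<b<1+\tau$ and a compact set $E\subset G$ with $\mu(E)>0$ such that, for all $y\in E$,
\[\mu(B(y,r))\leqslant Cr^a\quad(r>0),\qquad\limsup_{r\to0}\,r^{-b}\mu(B(y,r))=+\infty.\]
Splitting the integrals at distance $8\varepsilon$ from $y$ and using (\ref{Krho}) and $1<a<2$, we get
\begin{equation}\label{holder}
|K_\varepsilon*\mu(x)-R\mu(y)|\leqslant C\varepsilon^{a-1}\quad\text{for \ }y\in E,\ |x-y|\leqslant\varepsilon.
\end{equation}
We may assume that $0\in E$ is a point of $\mu$-density of $E$.

We first select suitable scales. The function $g(t):=\max\{t^a,t^b\}$ satisfies $g(st)\leqslant g(s)g(t)$. Take $t_j\to0$ with $t_j^{-b}\mu(B_{t_j})\to+\infty$. The function $r\mapsto\mu(B_r)/g(r/t_j)$ is bounded; let $r_j$ be a point where it is at least half of its supremum, and put $m_j:=\mu(B_{r_j})$. Comparison with the value at $t_j$ gives $\mu(B_{t_j})\leqslant2\|\mu\|(t_j/r_j)^b$, whence $r_j\to0$. Comparison with the value at $tr_j$ gives
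\begin{equation}\label{scale}
\mu(B_{tr_j})\leqslant2g(t)\,m_j\quad\text{for all \ }t>0.
\end{equation}
In particular, $m_j\geqslant r_j^b/C$.

Let $\mu_j(Q):=\mu(4r_jQ)/m_j$ for Borel sets $Q$. Then $R\mu_j(x)=(4r_j/m_j)R\mu(4r_jx)$; put $c_j:=R\mu_j(0)$. By (\ref{scale}), the quantities $m(\mu_j)$ and $\int_{B_6}|y|^{-1}\,d\mu_j(y)$ are bounded in $j$. So is $\|R\mu_j-c_j\|_{L^2(B_3)}$, as one sees by applying (\ref{L2}) to the part of $\mu_j$ in $B_6$, and the bound $|K(x-y)-K(-y)|\leqslant C|y|^{-2}$, $x\in B_3$, to the rest.

Put $\varepsilon_j:=r_j^{1/(a-1)}$, which is less than $r_j$ for large $j$. Apply Theorem~\ref{th-local} to $\mu_j*\varphi_{\varepsilon_j/(4r_j)}$ and $c_j$, with an admissible cutoff $\psi\leqslant1$ equal to $1$ on $B_{1/2}$. In the original variables the result reads
\begin{equation}\label{resc}
\frac1{m_j}\iint\psi\Bigl(\frac{x}{4r_j}\Bigr)\log\Bigl(\frac{4r_j}{m_j}\bigl|K_{\varepsilon_j}*\mu(x)-R\mu(0)\bigr|\Bigr)\varphi_{\varepsilon_j}(x-y)\,dx\,d\mu(y)\geqslant-C.
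\end{equation}
Only points $y\in B_{5r_j}$ contribute. If such $y$ belongs to $E$, then by (\ref{holder}) and the H\"older condition the argument of the logarithm is at most $Cr_j^{1+\tau-b}$, which is less than $1$ for large $j$. In any case it is at most $r_j^{-p}$ for some fixed $p>0$, because $|K_{\varepsilon_j}*\mu|\leqslant C/\varepsilon_j$. Furthermore, the factor $\psi$ equals $1$ when $y\in B_{r_j}$, and $\mu(B_{5r_j}\setminus E)=o(m_j)$ by (\ref{scale}) and the choice of the origin. The left-hand side of (\ref{resc}) is therefore at most
\[\bigl(1+\tau-b-o(1)\bigr)\log r_j,\]
which tends to $-\infty$. This is a contradiction.
\end{proof}

\begin{remark}
Both ends of the interval are attained. The arcsine distribution has dimension $1$ and zero field. For $\tau<1$, every Ahlfors regular measure of dimension $1+\tau$ has a field which is H\"older continuous of order $\tau$, and for $\tau=1$ one can take the uniform distribution on a disc.
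\end{remark}

\begin{corollary}\label{cor-ext}
Let $n\leqslant4$, let $F:\R^n\to\R^n$ be locally Lipschitz, and let $\mu$ be a measure such that $R\mu=F$ $\mu$-almost everywhere. Then $\mu=\mu'+\mu''$, where $\mu'$ is carried by a set of Hausdorff dimension at most $1$, and $\mu''$ vanishes on every Borel set of Hausdorff dimension less than $2$.
\end{corollary}

\begin{proof}
By Theorem~\ref{th-gap} with $\tau=1$, $\mu$ is the sum of its restrictions to the sets where $\underline{\dim}\,(\mu,x)\leqslant1$ and $\underline{\dim}\,(\mu,x)\geqslant2$. They have the stated properties by \cite[Theorem~6.9]{Mat}.
\end{proof}

\begin{remark}
With $F=\nabla Q$, the hypothesis is the balance of forces in the Gauss variational problem with an external field $Q\in C^{1,1}$. For local minimizers of interaction energies, lower bounds for the dimension of the support were derived from minimality in \cite{BCLR}. Corollary~\ref{cor-ext} needs neither minimality nor stability.
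\end{remark}

\subsection{Riesz kernels of order $\alpha<n$}

Here $n\geqslant3$ is arbitrary. For $1<\alpha<n$ put $s:=n+1-\alpha$, so that $1<s<n$. The gradient of $|x|^{\alpha-n}$ is a multiple of $x/|x|^{s+1}$, and the analogue of Theorem~\ref{th-main} would assert that $\limsup r^{-s}\mu(B(x,r))>0$ almost everywhere on the zero set of the corresponding field. Known examples show that this is never the case.

\begin{theorem}\label{th-riesz}
For every $1<s<n$ there are a measure $\mu$ on $\R^n$ and a set of positive $\mu$-measure at each point $x$ of which the integral $\int(x-y)|x-y|^{-s-1}\,d\mu(y)$ converges absolutely and vanishes. In particular, $\mu(B(x,r))=o(r^s)$ on this set.
\end{theorem}

\begin{proof}
Let $k$ be the integer with $s<k\leqslant s+1$. Then $k\leqslant n$, and it suffices to construct $\mu$ in $\R^k$, where $|x|^{1-s}$ is the Riesz kernel of order $\beta:=k+1-s\in(1,2]$.

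If $\beta<2$, take the $\beta$-Riesz equilibrium measure of the unit ball of $\R^k$. Its density is a multiple of $(1-|x|^2)^{-\beta/2}$, and its potential is constant in the ball \cite[Chapter~II, Section~3]{L}. At interior points the field converges absolutely, since $s<k$, and it vanishes there.

If $\beta=2$, then $k=s+1\geqslant3$. By \cite{W2} for $k=3$ and \cite{LVV} in general, there is a domain in $\R^k$ whose harmonic measure is not carried by any set of Hausdorff dimension $s$. A Kelvin transformation at the pole, cf.\ \cite[Section~3]{FZ}, turns it into the Newtonian equilibrium measure $\mu$ of a compact set, with the same property. The potential $U$ of $\mu$ is ${}\leqslant1$ everywhere and equals $1$ $\mu$-almost everywhere. Hence the points $x$ with $U(x)=1$ and $\underline{\dim}\,(\mu,x)>s$ form a set of positive measure, and at these points $\int|x-y|^{-s}\,d\mu(y)<+\infty$. With $\varphi_r$ now denoting the analogous mollifier in $\R^k$, the mean value property gives
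\[(1-U)*\varphi_r(x)\leqslant\int_{B(x,r)}|x-y|^{1-s}\,d\mu(y)=o(r).\]
As in the proof of Corollary~\ref{cor-max}, it follows that $\nabla(U*\varphi_r)(x)\to0$. By dominated convergence the field vanishes at $x$.
\end{proof}

\begin{remark}
The restriction $n\leqslant4$ in the logarithmic case comes from Theorem~\ref{th-id}. In $\R^4$ the measure is recovered from its potential by an operator of order four, and one integration by parts leaves a cubic expression in the Hessian, which matches the dimension of the equipotential surfaces. We do not know whether Theorem~\ref{th-main} and Corollary~\ref{cor-sharp} hold for $n\geqslant5$.
\end{remark}

\end{document}
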